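\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dir}{\mathbf{d}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Thin and arithmetic monodromy in large degree]{Thin and arithmetic monodromy for almost all symplectic hypergeometric groups}
\author{Claude}
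\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide Sarnak's question, thin or arithmetic, for a proportion tending to $1$ of the cyclotomic symplectic hypergeometric groups $\Gamma(f,g)$ of degree $n$, as $n\to\infty$. Outside a set of density zero, the group is free and thin if the Taylor coefficients of $g(x)/f(x)$ and $f(-x)/g(-x)$ are all positive, possibly after changing $x$ to $-x$, and it is arithmetic otherwise.

The proportion of thin groups converges to a positive constant, which we identify and show to be at most $4/21$. Thus more than four fifths of the symplectic hypergeometric groups of large degree are arithmetic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

To parameters $\alpha,\beta\in\mathbb{C}^n$ one attaches the \emph{hypergeometric operator}
\[
z\prod_{j=1}^n\Big(z\frac{d}{dz}+\alpha_j\Big)-\prod_{j=1}^n\Big(z\frac{d}{dz}+\beta_j-1\Big),
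\]
whose singular points are $0,1,\infty$, and the polynomials
\[
f(x)=\prod_{j=1}^n(x-e^{2\pi i\alpha_j}),\qquad g(x)=\prod_{j=1}^n(x-e^{2\pi i\beta_j}).
\]
When $f$ and $g$ are coprime, a theorem of Levelt \cite[Thm.~3.5]{BH} identifies the monodromy group of the operator with the \emph{hypergeometric group} $\Gamma(f,g)=\langle A,B\rangle$, where $A,B$ are the companion matrices of $f,g$.

For even $n\ge4$, let $\cP_n$ be the finite set of ordered pairs $(f,g)$ such that
\begin{enumerate}
\item $f$ and $g$ have degree $n$ and are products of cyclotomic polynomials;
\item $f$ and $g$ are coprime;
\item $f(0)=g(0)=1$.
\end{enumerate}
By Beukers and Heckman \cite{BH}, $\Gamma(f,g)$ then preserves an integral symplectic form $\Omega$, and it is Zariski dense in $\Sp_\Omega$ unless $f$ and $g$ are both polynomials in $x^k$ for some $k\geq2$. In particular it is Zariski dense when $f'(0)\neq g'(0)$.

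\begin{defn}
A Zariski dense subgroup of $\Sp_\Omega(\Z)$ is \emph{arithmetic} when its index is finite, and \emph{thin} otherwise.
\end{defn}

Sarnak \cite{Sa} asked which hypergeometric groups are thin. In the symplectic case the answer is known in degrees four and six. Brav and Thomas \cite{BT} found the first thin examples. Bajpai, Dona and Nitsche \cite{BDN,BDN2}, building on \cite{SV,Si,BDSS} and other work, settled degree four and all but three cases of degree six. Those three were recently decided by Riestenberg, Taha, Trettel and Wienhard \cite{RTTW}. Much of this classification rests on a separate computer certificate for each group. Every group turned out to be either arithmetic or virtually free, as suggested in \cite[Sect.~7]{BDN}.

In arbitrary degree, Singh and Venkataramana \cite{SV} proved arithmeticity when the leading coefficient of $f-g$ has absolute value at most $2$, and further arithmetic families appear in \cite{Sahu}. Fuchs, Meiri and Sarnak \cite{FMS} found infinite thin families in $\mathrm{O}(n-1,1)$. These results do not describe a typical pair, for which the leading coefficient of $f-g$ has size about $\sqrt n$ (see Section~\ref{se:random}). As recorded in \cite{Ve}, the common expectation has been that most hypergeometric groups are thin.

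In this article we answer Sarnak's question for almost all pairs in $\cP_n$.

\subsection{Methods}
Both halves of the answer are read off from the rational function $g/f$ on the unit disc.

For thinness we play ping pong with a convex cone and an involution, as in \cite{BT,BDN}. Our cone is defined by weighted supremum norms instead of a list of rays, so that one construction serves all large degrees. Long powers of the generators are controlled by the saddle point method \cite{Ha}. Short powers are controlled by a limiting system of integral operators, familiar from the study of descents of permutations \cite{ELR}.

For arithmeticity we prove a trace inequality for thin groups, in the spirit of J{\o}rgensen's inequality \cite{Jo}, with a constant independent of the degree. If it fails, there are too many pairs of vanishing cycles with small intersection number, and the criterion of \cite{SV,BDN2} applies. We produce these pairs by a random walk on the relative positions of two continued fraction Cantor sets, a space that comes from the work of Moreira and Yoccoz \cite{MY}. The walk is kept alive by submodularity of entropy, an idea related to the multislicing method of B\'enard and He \cite{BHe}.

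Finally, Fristedt's conditioning device \cite{Fr} shows that one of the two arguments applies to almost every pair. No computer calculation is used.

\subsection{Results}
For $(f,g)\in\cP_n$ put
\[
H_+(x)=\frac{g(x)}{f(x)},\qquad H_-(x)=\frac{f(-x)}{g(-x)}.
\]
Call the pair \emph{positive} if, for one choice of $\varepsilon=\pm1$, all Taylor coefficients at $0$ of both $H_+(\varepsilon x)$ and $H_-(\varepsilon x)$ are positive.

\begin{thm}\label{thm:main}
There is a constant $\Pi$ with $0<\Pi\le 4/21$ such that, as $n\to\infty$ through even integers:
\begin{enumerate}
\item the proportion of positive pairs in $\cP_n$ tends to $\Pi$;
\item for all but $o(|\cP_n|)$ of the positive pairs, $\Gamma(f,g)$ is thin and is freely generated by $A$ and $B$;
\item for all but $o(|\cP_n|)$ of the other pairs, $\Gamma(f,g)$ is arithmetic.
\end{enumerate}
\end{thm}

The constant has the following description. Write $\Phi_d$ for the cyclotomic polynomials, with $\Phi_1=1-x$, and $\varphi$ for Euler's function. Let $\xi_1,\xi_2,\ldots$ be independent random variables with density $\frac12e^{-|\xi|}$, and put
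\begin{equation}\label{eq:ell}
\ell(x)=\sum_{d\ge1}\frac{\xi_d}{\varphi(d)}\log\Phi_d(x),\qquad |x|<1.
\end{equation}
Then $\Pi$ is the probability that, on every circle $|x|=r<1$, both the maximum and the minimum of $\Re\ell$ are attained on the real axis.

\begin{cor}
Almost every symplectic hypergeometric group of large degree is either arithmetic or isomorphic to $\Z\ast\Z$. A positive proportion are thin, and more than $80\%$ are arithmetic.
\end{cor}

\begin{rmk}
So the expectation of generic thinness fails for the symplectic family. On the other hand, the dichotomy observed in degrees four and six holds with density one.
\end{rmk}

Theorem~\ref{thm:main} rests on two deterministic criteria. For $|x|<1$ let
\[
\lambda(x)=\log\frac{|1-x|}{1-|x|}\ge0 .
\]

\begin{thm}\label{thm:thin}
For every $K\geq 1$ there is $m_0$ with the following property. Let $(f,g)\in\cP_n$ and $m\ge m_0$, and suppose that both $H=H_+$ and $H=H_-$ satisfy
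\begin{equation}\label{eq:hyp}
m\lambda(x)\le\log\frac{H(|x|)}{|H(x)|}\le Km\lambda(x)\qquad(|x|<1).
\end{equation}
Then $(f,g)$ is positive, and $\Gamma(f,g)$ is thin and freely generated by $A$ and $B$.
\end{thm}

\begin{thm}\label{thm:ineq}
There is an absolute constant $C_0$ with the following property. Let $n\ge4$, and let $\Gamma<\Sp_\Omega(\Z)$ be a thin group of degree $n$ containing a transvection $T$. For $h\in\Gamma$ put $c_j=\operatorname{tr}(Th^j)-\operatorname{tr}(h^j)$. Then
\[
|c_1^2c_4-2c_1c_2c_3+c_2^3|\le C_0\,c_1^6 .
\]
\end{thm}

Theorem~\ref{thm:thin} is proved in Section~\ref{se:thin}, Theorem~\ref{thm:ineq} in Sections~\ref{se:walk} and~\ref{se:arith}, and Theorem~\ref{thm:main} in Section~\ref{se:random}. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

\section{Ping pong in large degree}\label{se:thin}

\subsection{Ping pong}\label{se:pingpong}
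We let $A$ and $B$ act on real polynomials $P$ of degree less than $n$, as multiplication by $x$ modulo $f$ and modulo $g$. Put $v=g-f$ and $P_0=v/x$, and define
\[
XP=\frac{P-P(0)f}{x},\quad YP=-\frac{P-P(0)g}{x},\quad TP=P+P(0)v,\quad JP=x^{n-1}P(1/x).
\]
Then $X=A^{-1}$ and $Y=-B^{-1}=-XT^{-1}$. Since $f$ and $g$ are palindromic, $E=X^{-1}J$ is an involution with $Ev=v$, $EXE=X^{-1}$ and $ETE=T^{-1}$. For $t\in\Z$ we have
\begin{equation}\label{eq:twist}
XT^t=(1+t)X+tY,\qquad XT^tEP=JP-tP(0)P_0 .
\end{equation}

For the rest of this section assume \eqref{eq:hyp}, with $K$ fixed and $m$ large. Let $c=H_\pm'(0)=P_0(0)$; we will see that $c\asymp m$. We always write $x=re^{i\theta}$ with $|\theta|\le\pi$. Put
\[
\sigma^2=\sigma(r)^2=1+\frac{cr}{(1-r)^2},\qquad
\Theta_\pm(x)=(1+\gamma\sigma^2\theta^2)|H_\pm(x)|+\sigma^2,
\]
where the small constant $\gamma=\gamma(K)>0$ is fixed in Section~\ref{se:coeff}. Define
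\[
\|P\|=\sup_{|x|<1}\,(1+r)\max\left(\frac{|(P/f)(x)|}{\Theta_+(x)},\frac{|(P/g)(-x)|}{\Theta_-(x)}\right).
\]
Our ping pong table is built from the convex cone
\[
\mathcal C=\{P:\ P(0)>0,\ \ \|JP\|\le1.1\,P(0),\ \ \|P\|\le\sqrt c\,P(0)\}.
\]

\begin{prop}\label{prop:cone}
If $\|Q\|\le1.1$ and $\|JQ\|\le\sqrt c$, then every product of copies of $X$ and $Y$, including the empty one, sends $P_0+Q$ into $\mathcal C$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Call an operator $XT^{t_j}\cdots XT^{t_1}E$ with $t_1\ne0$ a \emph{block}. By \eqref{eq:twist}, $XT^{t_1}E$ sends $v$, and each element of $\mathcal C$, to a nonzero multiple of some $P_0+Q$ as in Proposition~\ref{prop:cone}. Each further factor $XT^t$ is, up to sign, a nonzero nonnegative combination of $X$ and $Y$. So a block maps $\{v\}\cup\pm\mathcal C$ into $\pm\mathcal C$.

Let $W=X^{k_s}T^{t_s}\cdots X^{k_1}T^{t_1}$, with $s\geq1$ and all exponents nonzero. Conjugating by $E$ each maximal subword in which the $k_i$ are negative, we write $W=E^aW'E^b$ with $W'$ a nonempty product of blocks. Thus $E^aWv\in\pm\mathcal C$, whereas $E^av=v$ vanishes at $0$. So $Wv\neq v$. This also covers the powers of $X$, since $Tv=v$, and $T$ has infinite order. Hence $X,T$, and therefore $A,B$, are free generators.

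The group is Zariski dense because $c\neq0$. It has infinite index because it does not contain $\Z^2$. Positivity of the pair is part of \eqref{eq:hk} below.
\end{proof}

\subsection{Estimates for the coefficients}\label{se:coeff}
We argue along sequences of pairs with $m\to\infty$, and we pass to subsequences freely. Implied constants depend only on $K$. Let $H=\sum h_kx^k$ be either of $H_\pm$, with corresponding weight $\Theta$, and let $L=\log H$. The symbol $\oint$ denotes the mean over a circle $|x|=r$.

Expanding \eqref{eq:hyp} at $\theta=0$ and integrating gives
\[
\Big(r\frac d{dr}\Big)^2L\asymp\frac{mr}{(1-r)^2},\qquad rL'(r)\asymp\frac{mr}{1-r},\qquad c\asymp m,\qquad H(r)\ge(1-r)^{-m}.
\]
The Schwarz integral formula on the circle of radius $1-(1-r)/4$, together with \eqref{eq:hyp}, gives $|L'(z)|\lesssim m/(1-r)$ for $|z-r|\le(1-r)/2$. In particular $H(z/c)\to e^z$ locally uniformly. Since $e^{2\lambda}=1+4r\sin^2(\theta/2)/(1-r)^2$, Bernoulli's inequality and the lower bound for $H(r)$ yield
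\begin{equation}\label{eq:decay}
|H(x)|\lesssim \frac{H(r)}{(1+\sigma^2\theta^2)^{3}},\qquad \frac{\sigma^{10}}{H(r)}\lesssim1,\qquad \frac{\sigma^{10}}{H(r)}\to0\ \text{ if } cr\to\infty .
\end{equation}

Define $r_k$ by $r_kL'(r_k)=k$, so that $r_k\asymp k/(k+c)$. If $k$ is bounded, then $cr_k\to k$ and $h_k\sim c^k/k!$. If $k\to\infty$, the cubic Taylor remainder of $L(r_ke^{i\theta})$ is $O((cr_k)^{-1/2})$ for bounded $\sigma\theta$. Laplace's method and \eqref{eq:decay} then give $h_kr_k^k\sim\oint|H|$ on $|x|=r_k$. In both cases, for $k\geq1$,
\begin{equation}\label{eq:hk}
h_k>0,\qquad h_kr_k^k\asymp H(r_k)/\sigma(r_k),\qquad h_{k-1}\asymp r_kh_k .
\end{equation}
For the last estimate, note that $H(r)r^{-k}$ and $\sigma(r)$ change by bounded factors when $\log r$ moves by $O(1/\sigma)$ from $\log r_k$. For $k\ge2$ we get $h_k\gtrsim r_k^{-2}\sigma(r_k)^4\ge c^2$.

We fix $\gamma$ so small that $\oint\Theta\le1.1\oint|H|$ whenever $cr$ is large.

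\subsection{Words in $X$ and $Y$}
Let $Q$ be as in Proposition~\ref{prop:cone}. Split a word in $X,Y$ into maximal runs of equal letters, numbered $0,1,2,\ldots$ in the order in which they act. Denote their lengths by $k_0-1,k_1,k_2,\ldots$, so that $k_0\ge2$. By extending the word we may assume that there are infinitely many runs.

For a run of $X$ let $H_i=H_+$ and $\Theta_i=\Theta_+$, and represent a polynomial $P$ by the series $\widetilde P=(P/f)(x)$. For a run of $Y$ use $H_-$, $\Theta_-$ and $\widetilde P=(P/g)(-x)$. In both cases one letter deletes the constant term of $\widetilde P$ and divides by $x$. The numbers $h_j$ and $r_j$ will refer to the function $H_i$ of the run under discussion.

For $i\geq1$ let $F_i$ be the series representing the image of $P_0+Q$ at the start of run $i$, and let $F_0=H_0+x\widetilde Q$. Write $F_i=\sum_j a_{i,j}x^j=H_iG_i$. Since $H_{i+1}(x)H_i(-x)=1$,
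\begin{equation}\label{eq:rec}
G_{i+1}(x)=\sum_{j\ge0}a_{i,k_i+j}(-x)^j .
\end{equation}
Put $p_0=w_0=1$ and
\[
p_{i+1}=a_{i,k_i},\qquad q_{i+1}=a_{i,k_i-1},\qquad w_{i+1}(r)=\big(1/p_{i+1}+r/q_{i+1}\big)^{-1}.
\]

\begin{lem}\label{lem:runs}
There is $N_0=N_0(K)$ such that for large $m$ the following hold for all words and all $i$.
\begin{enumerate}
\item[(a)] $a_{i,j}\ge\frac1{10}h_jw_i(r_j)>0$ for all $j\ge0$.
\item[(b)] $|F_i(x)|\le10\,w_i(r)\Theta_i(x)$ for $|x|<1$.
\item[(c)] The first $N_0$ derivatives at $0$ of $G_i(-z/c)/p_i$ lie within $1/N_0$ of the moments of a probability measure on $[0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose not. Take a sequence of counterexamples with $m\to\infty$, in each of which $i$ is the first index that fails. A failure of (a) or (b) occurs at some radius $r$, where $r=r_j$ for (a). We may assume that $cr$ is bounded or tends to infinity. The number $N_0$ is chosen in Step~5, and no implied constant depends on it.

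\emph{Step 1: the first run.} Here $|x\widetilde Q|\le\frac{1.1r}{1+r}\Theta_0\le0.55\,\Theta_0$. So the $j$-th coefficient of $x\widetilde Q$ has modulus at most $(0.61+o(1))h_j$ if $j\to\infty$, and it is $O(c^{j-1})$ if $j$ is bounded. Also $G_0(z/c)\to1$. Hence $i\geq1$.

\emph{Step 2: an integral formula.} Let $u<i$, $k=k_u$ and $s=s_u=r_k$. By (a), (b) and Cauchy's estimate, $a_{u,j}\asymp h_jw_u(r_j)$. Given $r$, choose $\tilde s\in\{s,se^{-1/\sigma(s)}\}$ with $|\log(r/\tilde s)|\ge1/(2\sigma(s))$. On the circle $z=\tilde se^{i\vartheta}$ consider the complex measure
\[
d\nu_u=F_u(z)z^{-k}\,d\vartheta/(2\pi p_{u+1}).
\]
It has total mass $1$, and by \eqref{eq:decay} and \eqref{eq:hk},
\begin{equation}\label{eq:nu}
d|\nu_u|\lesssim\sigma(s)(1+\sigma(s)^2\vartheta^2)^{-2}\,d\vartheta .
\end{equation}
We have $q_{u+1}/p_{u+1}=\int z\,d\nu_u\lesssim s$. The reverse bound follows from \eqref{eq:hk}, as $w_u$ is nonincreasing. So $w_{u+1}(r)\asymp p_{u+1}s/(s+r)$. By \eqref{eq:rec} and the residue theorem,
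\begin{equation}\label{eq:cauchy}
G_{u+1}(x)=C_{u+1}(x)+\mathbf 1_{r>\tilde s}\,(-x)^{-k}F_u(-x),\qquad C_{u+1}(x)=p_{u+1}\int\frac{z\,d\nu_u}{z+x}.
\end{equation}

The choice of $\tilde s$ gives $|z+x|\gtrsim(r+s)/\sigma(s)$. It also gives $|z+x|\gtrsim(r+s)/\sigma(r)$, because $\sigma(r)\asymp\sigma(s)$ when $|r-\tilde s|$ is small compared with $(r+s)/\sigma(r)$. If $|\theta|\le\pi/2$ and $|\vartheta|\le\pi/4$, then $|z+x|\gtrsim r+s$. With \eqref{eq:nu} we obtain
\begin{equation}\label{eq:Cbound}
|C_{u+1}(x)|\lesssim \sigma(r)w_{u+1}(r),\qquad |C_{u+1}(x)|\lesssim w_{u+1}(r)\ \text{ if }|\theta|\le\pi/2 .
\end{equation}

The second term in \eqref{eq:cauchy} is measured by
\[
\rho_{u+1}=\mathbf 1_{r>\tilde s}\,\frac{w_u(r)}{r^kw_{u+1}(r)}\asymp\mathbf 1_{r>\tilde s}\,\frac{w_u(r)}{w_u(r_{k-1})h_{k-1}r^{k-1}} .
\]
If $k\ge2$, this is $O\big(\frac{\sigma(s)}{H_u(s)}\min(1,s/r)\big)$. If $k=1$, it is $O(\min(1,s_{u-1}/r))$. So it is always bounded. When $cr\to\infty$, it tends to $0$ if $k_u\ge2$, and also if $k_u=k_{u-1}=1$. In that range we therefore have $\rho_1\to0$, and $\rho_i\rho_{i-1}\to0$ for $i\ge2$.

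Now $H_i(x)F_{i-1}(-x)=G_{i-1}(-x)$. For $i\ge2$, two applications of \eqref{eq:cauchy} give
\[
|F_i-H_iC_i|\lesssim w_i(r)\big(\rho_i\sigma+\rho_i\rho_{i-1}\Theta_i\big).
\]
For $i=1$ the bound is $w_1\rho_1\Theta_1$, since $|G_0(-x)|\lesssim\Theta_1(x)$. Thus $F_i=O(w_i\Theta_i)$ always, and $F_i=H_iC_i+o(w_i\Theta_i)$ when $cr\to\infty$.

\emph{Step 3: large radii.} Let $cr\to\infty$. If $\sigma|\theta|\to\infty$, then $H_iC_i$ and $w_iH_i$ are both $o(w_i\Theta_i)$, by \eqref{eq:Cbound}. Otherwise $\theta\to0$, and we claim that $C_i(x)\sim w_i(r)$. If $k_{i-1}\to\infty$, this holds because $\nu_{i-1}$ concentrates at $s_{i-1}$, by \eqref{eq:nu}. If $k_{i-1}$ is bounded, then $s_{i-1}/r\to0$ and both sides are asymptotic to $q_i/r$. Therefore
\[
F_i=w_i(r)H_i+o(w_i\Theta_i)
\]
uniformly on the circle. This gives (a) and (b) with constants $1+o(1)$.

\emph{Step 4: small radii.} It remains to treat bounded $cr$, and (c). By a diagonal argument, each of $i,k_{i-1},k_{i-2},\ldots$ is constant or tends to infinity, and for $u=i,i-1,\ldots$ the functions $G_u(z/c)/p_u$ converge locally uniformly to entire functions $\widehat G_u$. If $k_{u-1}\to\infty$, then $\widehat G_u=1$ by \eqref{eq:cauchy}, and $w_u(|z|/c)\sim p_u$. For $u=i$ this proves (a)--(c), so we may assume that $k_{i-1}$ is constant.

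Suppose that $k_u=k$ is constant and that $\widehat G_u(z)=\int_0^1e^{-tz}d\mu(t)$ for a signed measure $\mu$. Then \eqref{eq:rec} and Taylor's formula show that $\widehat G_{u+1}(z)=\int_0^1e^{-tz}\phi(t)\,dt$, where
\begin{equation}\label{eq:volterra}
\phi(t)=b\int_0^{1-t}(1-t-t')^{k-1}d\mu(t'),\qquad b>0,\qquad\int_0^1\phi=1 .
\end{equation}
Moreover $\phi(0)=\lim cq_{u+1}/p_{u+1}$. Call $\widehat G_u$ \emph{monotone} if $\mu$ is the unit mass at $0$ or has a nonnegative nonincreasing density. By \eqref{eq:volterra}, this property passes from $u$ to $u+1$.

Assume that $\widehat G_{i-1}$ is monotone, and apply \eqref{eq:volterra} with $u=i-1$. The substitution $t'=(1-t)t''$ and the inequality $1-t-t'\le(1-t)(1-t')$ give
\[
(1-t)^k\le\phi(t)/\phi(0)\le(1-t)^{k-1}.
\]
So $k\le\phi(0)\le k+1$. Since $w_i(|z|/c)/p_i\to\phi(0)/(\phi(0)+|z|)$, we get
\[
\frac{a_{i,j}}{h_jw_i(r_j)}\to\frac{\phi(0)+j}{\phi(0)}\int_0^1\phi(t)(1-t)^jdt\ge\frac{k+j}{k+j+1}\ge\frac12 .
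\]
Integration by parts gives $|\widehat G_i(z)|\le(1+|e^{-z}|)\min(1,2\phi(0)/|z|)$, which is (b) with constant $3$. Condition (c) holds with error $o(1)$. This is the desired contradiction.

If, going back from $i$, we reach run $0$ or a run whose length tends to infinity, then some $\widehat G_u$ equals $1$ and $\widehat G_{i-1}$ is monotone. The only case left is an infinite chain of runs of constant lengths.

\emph{Step 5: infinite chains.} By (b), $|\widehat G_u(z)|\lesssim k_{u-1}(1+|e^{-z}|)$ for $u<i$. By \eqref{eq:rec}, each $\widehat G_u$ is then $O(1/|z|)$ on the imaginary axis. By the Paley--Wiener theorem it is the Laplace transform of some $\phi_u\in L^2[0,1]$, and by \eqref{eq:volterra} all $\phi_u$ are Lipschitz. It suffices to find $u\le i-3$ with
\begin{equation}\label{eq:prim}
\int_0^\tau\phi_u\ge0\qquad(0\le\tau\le1).
\end{equation}
Indeed, \eqref{eq:volterra} then gives $\phi_{u+1}\ge0$, so that $\widehat G_{u+2}$ is monotone.

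First, \eqref{eq:prim} holds if $l=k_{u-1}$ is at least a constant $l_0(K)$. Let $F=e^z\widehat G_{u-1}$, and let $a$ be its $l$-th coefficient. On the line $z=l+\sqrt{-1}\,y$, the measure $d\nu=F(z)z^{-l-1}dy/(2\pi a)$ has mass $1$. By (a), (b) and Stirling's formula, $d|\nu|\lesssim l^{-1/2}(1+y^2/l)^{-3}dy$. Laplace inversion gives, for $0<t<1$,
\[
\phi_u(t)=\int ze^{-tz}d\nu=le^{-tl}\Big(1+O\Big(\frac{1+tl}{\sqrt l}\Big)\Big),
\]
and \eqref{eq:prim} follows for large $l$.

Otherwise $k_u<l_0$ for all $u\le i-4$. Consider all chains $(\phi_u)_{u\le0}$ obeying \eqref{eq:volterra} with lengths below $l_0$ and the limiting forms of (a) and (b). Their members are uniformly bounded and uniformly Lipschitz. We claim that, for large $N_0$, the validity of (c) along such a chain forces \eqref{eq:prim} for $\phi_0$. If not, let $N_0\to\infty$ and take a uniform limit of counterexamples. By (c), the limit chain consists of probability densities. By \eqref{eq:volterra} they are nonincreasing, so $\int_0^\tau\phi_0\ge\tau$ in the limit. Uniform convergence then gives $\int_0^\tau\phi_0\ge\tau/2$ for the late counterexamples, which is absurd. This fixes $N_0$ and completes the proof.
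\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
For $P=P_0+Q$ we have $P(0)=c+O(1)$ and $\|P\|\lesssim c$. Also $\|JP\|\le4+\sqrt c$, since $JP_0=g-f$. So $P\in\mathcal C$.

Let $P$ and $P'$ now be the polynomials before and after run $i$, and put $k=k_i$ and $s=s_i$. Then $P'(0)=p_{i+1}=:p>0$. The two series in the definition of $\|P'\|$ are $F_{i+1}(x)$ and $G_{i+1}(-x)$. So $\|P'\|\lesssim p$, by Lemma~\ref{lem:runs}(b), \eqref{eq:cauchy} and \eqref{eq:Cbound}.

To bound $\|JP'\|$, assume by symmetry that the run consists of the letter $X$. For $i\geq1$,
\[
JP'=x^kJP-fU,\qquad U(x)=\sum_{j=1}^ka_{i,k-j}x^{j-1}=p\int\frac{z\,d\nu_i}{1-zx}.
\]
For $i=0$ the factor $x^k$ becomes $x^{k-1}$ and the term $j=k$, of size $O(1)$, is omitted. We have $p_1\gtrsim c^2$, and $p_{i+1}\gtrsim h_kw_i(r_k)\gtrsim p_ih_{k+1}/c\gtrsim cp_i$ for $i\geq 1$. So $\|JP\|=o(p)$ by induction on $i$. It remains to show that
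\[
(1+r)\max\left(\frac{|U(x)|}{\Theta_+(x)},\frac{|U(-x)H_-(x)|}{\Theta_-(x)}\right)\le(1+o(1))p .
\]

If $s\to0$, then $U=o(p)$. Otherwise $k\to\infty$. Then $|U|\lesssim p/(1-r)\lesssim p\sigma$ everywhere, and \eqref{eq:nu} gives
\[
U(-x)=p\Big(\frac s{1+sx}+o(1)\Big)\qquad\text{if }|\theta|\le\pi/2\text{ or }r\le1/2 .
\]
This settles the case $r\to0$. In the remaining case $\sigma\to\infty$. The first entry of the maximum is then $o(p)$, and so is the second unless $\theta\to0$. If $\theta\to0$, we conclude from $(1+r)s/(1+sr)\le1$.
\end{proof}

\section{A random walk on double cosets}\label{se:walk}

Fix an integer $N\ge1$. Let $\Lambda<\SL_2(\Z)$ be generated by $U=\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$ and its transpose $U^{\mathsf T}$. In this section we prove the following counting statement.

\begin{prop}\label{prop:walk}
There is $C=C(N)$ such that for every $b>0$ the following holds for all sufficiently small $|\epsilon|>0$. If $M_*\in\SL_2(\R)$ has upper left entry $\epsilon$, then at least $|\epsilon|^{-b}$ elements $u\in\Lambda$ satisfy $\|uM_*u'\|\le C$ for some $u'\in\Lambda$.
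\end{prop}

We will choose a small $\eta>0$ and then a large integer $s_0$. We define $\Xi$ by $|\epsilon|=\Xi^{-12s_0}$, so that $\Xi\to\infty$. Implied constants may depend on $N,\eta,s_0$, but not on $\Xi$ or $M_*$. The constants $C_1,C_2$ below are absolute.

\subsection{The walk}
Since the harmonic series diverges, for large $j_0$ the continued fractions with partial quotients in $\{N,2N,\ldots,j_0N\}$ form a set of dimension $\delta>1/2$. Put $\kappa=2\delta-1$ and $\kappa'=\kappa\eta/3$, and assume that $\eta\le\kappa/4$.

Consider the semigroup generated by the matrices $U^j(U^{\mathsf T})^{j'}$ with $1\le j,j'\le j_0$. Let $S$ consist of its elements with $\|u\|^2\asymp\Xi$, together with their inverses. Write $\dir(u)$ for the line most contracted by $u$. The standard count of continuants with bounded digits \cite{He}, together with bounded distortion, gives
\begin{equation}\label{eq:frostman}
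|S|\asymp\Xi^\delta,\qquad \#\{u\in S:\dir(u)\in I\}\lesssim|S|\,|I|^\delta\quad\text{for arcs with }|I|\ge1/\Xi .
\end{equation}

Use Iwasawa coordinates $(\R/\Z)\times\R^2$ on $\SL_2(\R)$, and let $\cK=(\R/\Z)\times[-R,R)^2$ for a large fixed integer $R$. Let $\cQ_s$ be the partition of $\cK$ into dyadic cubes of side $\asymp\Xi^{-s}$. A pair $e=(u,u')\in S^2$ acts by $eM=uMu'^{\mathsf T}$. This map preserves Haar measure, and
\begin{equation}\label{eq:linear}
e(\exp(z)M)=\exp(\Ad_uz)\,eM .
\end{equation}
Call $e$ an \emph{edge at} $M\in\cK$ if $eM\in\cK$, and let $\deg M$ be the number of edges at $M$. Our walk moves along a uniformly chosen edge. As $S=S^{-1}$, the probability measure $\pi=Z^{-1}\deg M\,dM$ is stationary, where $Z=\int_\cK\deg M\,dM$.

In singular bases for $u$ and $u'$, the map $e$ multiplies the four entries of $M$ by factors of size $\Xi,1,1,\Xi^{-1}$. So for $e$ to be an edge, $M$ must send $\dir(u')^\perp$ to within $O(1/\Xi)$ of $\dir(u)$, and each $e$ is an edge on a set of measure $\asymp1/\Xi$. Hence $Z\asymp\Xi^\kappa$.

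Let $\operatorname{col}M$ be the number of pairs of edges at $M$ whose directions $\dir(u)$ make an angle at most $\Xi^{-\eta}$. Consider a pair for which this angle is about $\rho$, where angles below $1/\Xi$ are counted as $1/\Xi$. The two directions $\dir(u')$ then make an angle $O(\rho)$, and the admissible $M$ have measure $O(\Xi^{-2}/\rho)$. By \eqref{eq:frostman} there are $O(\Xi^{4\delta}\rho^{2\delta})$ such pairs. Summing over dyadic $\rho$ gives
\begin{equation}\label{eq:second}
\int_\cK\operatorname{col}M\,dM\lesssim Z^2\,\Xi^{-3\kappa'} .
\end{equation}

Call a cube of $\cQ_6$ \emph{good} if the set of edges is constant on it and satisfies
\[
\deg\ge Z\,\Xi^{-\kappa'},\qquad\operatorname{col}\le\Xi^{-\kappa'}\deg^2 .
\]
Call a point \emph{regular} if its cube in $\cQ_7$ lies in a good cube and does not touch the boundary of that cube. Since each $e$ is $O(\Xi)$-Lipschitz, the cubes with a nonconstant set of edges have Haar measure $O(|S|^2\Xi^{-5})$. The density of $\pi$ is $O(\Xi)$. Together with \eqref{eq:second} and Markov's inequality, this gives
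\begin{equation}\label{eq:irreg}
\pi(\text{irregular points})\lesssim\Xi^{-\kappa'} .
\end{equation}

Call a path with edges $(u_t,u_t')$ \emph{straight} if $\dir(u_{t+1})$ and $\dir(u_t^{-1})$ always make an angle at least $\Xi^{-\eta}/2$. A step from a regular point violates this condition with probability at most $\Xi^{-\kappa'/2}$. On a straight path of bounded length $t$, induction on the length shows that
\begin{equation}\label{eq:straight}
\|u_t\cdots u_1\|\gtrsim\Xi^{(1/2-\eta)t},\qquad \angle\big(\dir(u_t\cdots u_1),\dir(u_1)\big)\lesssim\Xi^{\eta-1}.
\end{equation}
Indeed, for $W=u_t\cdots u_2$ straightness gives $\|Wu_1\|\gtrsim\Xi^{-\eta}\|W\|\|u_1\|$, while $Wu_1$ stretches $\dir(u_1)$ by at most $\|W\|/\|u_1\|$.

\subsection{Entropy}
For a probability measure $\mu$ on $\cK$ let
\[
D_\mu(s)=\sum_{Q\in\cQ_s}\mu(Q)\log\frac{\mu(Q)}{\pi(Q)}.
\]
This quantity is nonnegative and nondecreasing in $s$. The next lemma says that a lack of entropy moves from fine scales to coarse scales only slowly.

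\begin{lem}\label{lem:entropy}
Let $\mu$ be supported on regular points, and let $\mu'$ be its image after one step. Then for $s\geq10$ in any bounded range,
\[
D_{\mu'}(s)\le\frac13\sum_{j=-1}^1D_\mu(s+j+C_1\eta)+O(1).
\]
\end{lem}

\begin{proof}
On each good cube $Q$ use the chart $z\mapsto\exp(z)M_Q$, where $M_Q\in Q$. Let $\mu_Q$ be the normalized restriction of $\mu$, viewed on $\mathfrak{sl}_2(\R)$. For a symmetric convex body $V$ put
\[
I_Q(V)=\int\log\frac{\mu_Q(z+V)\operatorname{vol}Q}{\operatorname{vol}V}\,d\mu_Q(z).
\]
Up to $O(1)$, this is the relative entropy of $\mu_Q$ with respect to normalized volume, computed on any partition into sets comparable to translates of $V$. Any two bodies are comparable to dyadic boxes in a common basis, by John's theorem and simultaneous diagonalization. So monotonicity and submodularity of Shannon entropy give, up to $O(1)$,
\begin{equation}\label{eq:submod}
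I_Q(V')\le I_Q(V)\ \text{ if }V\subset V',\qquad I_Q(V)+I_Q(V')\le I_Q(V\cap V')+I_Q(V+V').
\end{equation}

Let $B_s$ be the ball of radius $\Xi^{-s}$. For $s\geq 9$ we have $D_\mu(s)=D_\mu(6)+\sum_Q\mu(Q)I_Q(B_s)+O(1)$. Next, split both $\mu'$ and the stationary measure $\pi$ according to the edge used, and apply the log-sum inequality. A cell of $e^{-1}\cQ_s$ that contains a regular point lies inside a good cube, where the degree is constant. By \eqref{eq:linear} we obtain
\[
D_{\mu'}(s)\le D_\mu(6)+\sum_Q\mu(Q)\operatorname*{avg}_{e\text{ at }Q}I_Q(\Ad_u^{-1}B_s)+O(1).
\]
Three random edges at $Q$ have pairwise $\Xi^{-\eta}$-separated directions, except with probability $3\Xi^{-\kappa'}$, and $I_Q=O(\log\Xi)$. So it suffices to prove, for a separated triple, that
\begin{equation}\label{eq:triple}
\sum_{i=1}^3I_Q(\Ad_{u_i}^{-1}B_s)\le\sum_{j=-1}^1I_Q(B_{s+j+C_1\eta})+O(1).
\end{equation}

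Suppose first that the $\dir(u_i)$ are three fixed distinct lines. Let $\mathfrak b_i$ be the subalgebra preserving the $i$-th line, and let $\mathfrak n_i\subset\mathfrak b_i$ be its nilpotent line. Write $V_i=\Ad_{u_i}^{-1}B_s$. Up to constant factors,
\[
P_i:=V_i\cap B_s=(\mathfrak b_i\cap B_s)+B_{s+1},\qquad R_i:=V_i+B_s=(\mathfrak n_i\cap B_{s-1})+B_s .
\]
The three planes $\mathfrak b_i$ meet only in $0$, and the three lines $\mathfrak n_i$ are independent. Applying \eqref{eq:submod} repeatedly gives, up to $O(1)$,
\begin{gather*}
I_Q(V_i)\le I_Q(P_i)+I_Q(R_i)-I_Q(B_s),\\
\sum_i I_Q(P_i)\le I_Q(B_{s+1})+2I_Q(B_s),\qquad \sum_i I_Q(R_i)\le I_Q(B_{s-1})+2I_Q(B_s).
\end{gather*}
Adding these inequalities proves \eqref{eq:triple} without the term $C_1\eta$.

In general, a matrix $k$ with $|\det k|=1$ and norm at most $\Xi^{C\eta}$, with $C$ absolute, moves the three directions to the fixed ones. Let $a_i\in\SL_2(\R)$ have norm $\sqrt\Xi$, with $\dir(a_i)$ the $i$-th fixed line. Then $\|u_ik^{-1}a_i^{-1}\|\lesssim\|k\|$. We apply the previous case to the image of $\mu_Q$ under $\Ad_k$. By monotonicity, passing to and from these coordinates only increases $s$ by an absolute multiple of $\eta$.
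\end{proof}

\subsection{The starting measure}
\begin{lem}\label{lem:start}
There is a probability measure $\mu_0$ on $\Lambda M_*\Lambda\cap\cK$ with
\[
D_{\mu_0}(s)\le3\max(s-s_0,0)\log\Xi+O(1).
\]
\end{lem}

\begin{proof}
We first show that every bounded matrix $\left(\begin{smallmatrix}0&-1/x_1\\x_1&z_1\end{smallmatrix}\right)$ lies within $O(|\epsilon|^{1/4})$ of $\Lambda M_*\Lambda$. We have
\[
(U^{\mathsf T})^kM_*U^l=\begin{pmatrix}\epsilon&y\\x&z\end{pmatrix},\qquad x=x_0+Nk\epsilon,\quad y=y_0+Nl\epsilon,\quad z=\frac{1+xy}\epsilon .
\]
Thus $z-z_1=Nx(l-\psi(k))$, where $\psi(k)=(z_1-1/\epsilon)/(Nx)-y_0/(N\epsilon)$. Let $k$ run over $|\epsilon|^{-3/4}$ consecutive integers with $x=x_1+O(|\epsilon|^{1/4})$. There $|\psi''|\asymp|\epsilon|$. By van der Corput's second derivative test \cite[Thm.~2.2]{GK} and the Erd\H{o}s--Tur\'an inequality, $\psi(k)$ has discrepancy $O(|\epsilon|^{1/4})$ modulo $1$. So we can arrange that $z=z_1+O(|\epsilon|^{1/4})$, and then $y=(\epsilon z-1)/x$ is as required.

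By stationarity and \eqref{eq:irreg}, the regular points $M$ from which a straight path of length $2s_0$ starts have $\pi$-measure at least $1/2$. For such a point, \eqref{eq:straight} gives $u,u'\in\Lambda$ with $M'=uMu'\in\cK$ and $\Xi^{s_0}\lesssim\|u\|^2\lesssim\Xi^{2s_0}$. Choose a nilpotent matrix $\zeta$ of norm $1$ with $\|u^{-1}\zeta u\|=\|u\|^{-2}$. For some $k,k'\in\{1,U\}$, the upper left entry of $k\zeta M'k'^{\mathsf T}$ has modulus $\gtrsim1$. So for some $\tau=O(1)$, the matrix $k(1+\tau\zeta)M'k'^{\mathsf T}$ has upper left entry $0$.

Approximate this matrix by an element of $\Lambda M_*\Lambda$, and undo $k,k',u,u'$. We obtain a point of $\Lambda M_*\Lambda$ whose distance from $M$ is
\[
O(\|u\|^{-2}+\|u\|^2|\epsilon|^{1/4})=O(\Xi^{-s_0}).
\]
Move the mass that $\pi$ places at $M$ to this point, and normalize. The resulting measure satisfies $\mu_0(Q)\lesssim\pi(Q)$ for $Q\in\cQ_{s_0}$, and it is supported in good cubes. The bound follows.
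\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Start the walk from $\mu_0$. Let $\mu_t$ be its law at time $t$, conditioned on all earlier positions being regular. Let $\epsilon_t$ be the $\mu_t$-measure of the irregular set. By \eqref{eq:irreg},
\[
\epsilon_t\le\frac{D_{\mu_t}(10)+1}{\kappa'\log\Xi-O(1)} .
\]
Conditioning on the regular set multiplies $D_{\mu_t}(s)$, for $s\ge7$, by at most $(1-\epsilon_t)^{-1}$, up to an additive $O(1)$.

Let $\chi(s)=\cosh(\eta(s-10))$. Then $\frac13\sum_j\chi(s+j+C_1\eta)\le e^{C_2\eta^2}\chi(s)$. Lemmas~\ref{lem:entropy} and~\ref{lem:start} give by induction, as long as $\sum_{t'<t}\epsilon_{t'}\le1/4$,
\[
D_{\mu_t}(s)\le\frac{12}\eta\,e^{-\eta(s_0-10)+C_2\eta^2t}\,\chi(s)\log\Xi+O(1).
\]
Here the case $s<10$ follows from the case $s=10$ by monotonicity. Put $t_1=\lfloor s_0/(2C_2\eta)\rfloor$. For $t\le t_1$, the exponential factor is at most $e^{10\eta-\eta s_0/2}$. So if $s_0$ is large in terms of $\eta$, and $\Xi$ is large, then $\sum_{t\le t_1}\epsilon_t\le1/4$.

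Hence, from some starting point in $\Lambda M_*\Lambda$, the walk is regular and straight for $t_1$ steps with probability at least $1/2$. This gives at least $\frac12(Z\,\Xi^{-\kappa'})^{t_1}$ paths. By \eqref{eq:frostman} and \eqref{eq:straight}, the product $u_{t_1}\cdots u_1$ determines $u_1$ up to $O(\Xi^\eta)$ choices, then $u_2$, and so on. Given the current point and $u_t$, there are $O(1)$ choices of $u_t'$. The number of distinct products is therefore
\[
\gtrsim\Xi^{(\kappa-\kappa'-\eta)t_1}\ge\Xi^{\kappa t_1/2}\ge|\epsilon|^{-\kappa/(100C_2\eta)} .
\]
It remains to choose $\eta$ small in terms of $b$.
\end{proof}

\section{Arithmeticity}\label{se:arith}

\subsection{Vanishing cycles of a thin group}
Let $\Gamma$ and $T$ be as in Theorem~\ref{thm:ineq}. Write $T=1+v\otimes\omega$, with $v$ an integral vector and $\omega$ an integral linear form. Rescale $\Omega$ so that $\omega=\Omega(v,\cdot)$, and put $c(h)=\Omega(v,hv)$, so that $c_j=c(h^j)$. For $w\in\Gamma v$ the form $\Omega(w,\cdot)$ is integral, and $T_w=1+w\otimes\Omega(w,\cdot)$ lies in $\Gamma$.

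By \cite[Lemma~1]{BDN2}, which rests on \cite{SV}, a Zariski dense subgroup of $\Sp_\Omega(\Z)$ has finite index if it contains two transvections with independent orthogonal directions. So for $w,w'\in\Gamma v$ we have $\Omega(w,w')=0$ only if $w'=\pm w$. In this subsection, implied constants may depend on $\Gamma$ and $T$.

\begin{lem}\label{lem:count}
The elements $h\in\Gamma$ with $0<|c(h)|\le V$ lie in $O(V^{2n+1})$ double cosets of $\langle T\rangle$.
\end{lem}

\begin{proof}
Let $w,w'\in\Gamma v$ satisfy $\omega(w)=\omega(w')=c\ne0$ and $w\equiv w'\pmod{c^2}$. Then $\Omega(w,T^kw')=\Omega(w,w')-kc^2$ vanishes for some $k$, and so $T^kw'=w$. Hence the vectors $w\in\Gamma v$ with $\omega(w)=c$ form at most $c^{2n}$ orbits of $\langle T\rangle$.

It remains to see that $\langle T\rangle$ has finite index in the stabilizer of $v$. By irreducibility, $\Gamma v\setminus\{\pm v\}$ contains a basis $\mathcal B$ of $\mathbb Q^n$. The stabilizer permutes the finitely many orbits above, so a subgroup of finite index moves each vector of $\mathcal B$ within its $\langle T\rangle$-orbit. An element of this subgroup is symplectic and acts trivially modulo $\mathbb{Q}v$. So it has the form $1+y\,v\otimes\omega$, and its action on $\mathcal B$ shows that $y\in\Z$.
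\end{proof}

For $c(h)\ne0$ define the Schur complement $\Sigma(h)=h-c(h)^{-1}\,hv\otimes(\omega\circ h)$.

\begin{prop}\label{prop:schur}
For every $\varepsilon>0$ we have $\|\Sigma(h)\|\lesssim_\varepsilon|c(h)|^{1+\varepsilon}$.
\end{prop}

\begin{proof}
Suppose that the ratio of the two sides tends to infinity along a sequence. For $a,a'\in\mathcal B$ consider
\[
M(h)=\begin{pmatrix}\Omega(v,hv)&\Omega(v,ha')\\ \Omega(a,hv)&\Omega(a,ha')\end{pmatrix},\qquad \det M(h)=c(h)\,\Omega(a,\Sigma(h)a').
\]
After passing to a subsequence and possibly changing the sign of $a'$, we can fix $a,a'$ with $D=\det M(h)\gtrsim|c(h)|\,\|\Sigma(h)\|$. Then $D\to\infty$. The upper left entry of $M_*=M(h)/\sqrt D$ is nonzero and has modulus at most $D^{-\varepsilon'}$, for some $\varepsilon'>0$.

Multiplying $h$ on the left by $\langle T,T_a\rangle$, and on the right by $\langle T,T_{a'}\rangle$, performs elementary row and column operations on $M(h)$. On each side these include the group $\Lambda$ of Section~\ref{se:walk}, with $N=|\Omega(v,a)\Omega(v,a')|$.

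The Pfaffian of the vectors $v,a,hv,ha'$ is $\pm N-D\neq0$, so they are independent. Hence $\langle T,T_a\rangle\cap h\langle T,T_{a'}\rangle h^{-1}=1$, and different left factors give different products. For any fixed $b$, Proposition~\ref{prop:walk} now yields at least $D^{b\varepsilon'}$ elements $h'\in\Gamma$ with $\det M(h')=D$ and $\|M(h')\|\lesssim\sqrt D$.

For each of them, $v$ and $h'v$ are independent by the same Pfaffian argument, so $c(h')\ne0$. The off-diagonal entries of $M(T^kh'T^l)$ are nonconstant integral affine functions of $k$ and of $l$ respectively. So each double coset contains $O(D)$ of our elements. By Lemma~\ref{lem:count} there are $O(D^{n+2})$ of them in total, which is a contradiction for large $b$.
\end{proof}

\subsection{The trace inequality}
\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
If $c_1=0$, then $hv=\pm v$ and all $c_j$ vanish. So let $c=c_1\neq0$, and put
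\[
R_h(z)=\sum_{j\ge1}c_jz^j,\qquad b_h(z)=\det(1-zh)R_h(z)=cz\det(1-z\Sigma(h)).
\]
The last equality is the determinant formula for a rank one perturbation. Let $\varrho(h)\in(0,\infty]$ be $|c|$ times the least modulus of a nonzero root of $b_h$. Then $\|\Sigma(h)\|\ge|c|/\varrho(h)$.

Replacing $h$ by $hT^k$ leaves $b_h$ unchanged and replaces $1/R_h$ by $1/R_h-k$. For $h'=(hT^k)^2$, the series $R_{h'}(z^2)$ is the even part of $R_{hT^k}(z)$. Therefore
\[
b_{h'}(z^2)=b_h(z)b_h(-z)(\mathcal E(z)-k),\qquad \mathcal E(z)=\frac12\Big(\frac1{R_h(z)}+\frac1{R_h(-z)}\Big),
\]
and $c(h')=c^2(k-\mathcal E(0))$. Take the three integers $k$ with $1\le k-\mathcal E(0)<4$, so that $c^2\le c(h')\le4c^2$.

Suppose that all three elements $h'$ have $\varrho(h')\ge\varrho$. On the disc $|z|<\sqrt\varrho/(2|c|)$, the meromorphic function $\mathcal E$ then omits the three values $k$, and every nonzero root of $b_h$ in this disc is a pole of $\mathcal E$. By Montel's theorem there is an absolute constant $\varepsilon_0>0$ such that
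\begin{equation}\label{eq:montel}
|\mathcal E(z)-\mathcal E(0)|\le1\qquad\text{for }|z|\le\varepsilon_0\sqrt\varrho/|c| .
\end{equation}
In particular $\varrho(h)\ge\varepsilon_0\sqrt\varrho$. So one of the three elements satisfies $\varrho(h')/\varepsilon_0^2\le(\varrho(h)/\varepsilon_0^2)^2$.

If $q=\varrho(h)/\varepsilon_0^2<1$, then iteration gives elements $h^{(j)}$ with
\[
0<|c(h^{(j)})|\le(4|c|)^{2^j},\qquad \varrho(h^{(j)})\le\varepsilon_0^2\,q^{2^j}.
\]
This contradicts Proposition~\ref{prop:schur}. Hence $\varrho(h)\ge\varepsilon_0^2$ for all $h$ with $c(h)\neq 0$, and \eqref{eq:montel} holds with $\varrho=\varepsilon_0^2$. The coefficient of $z^2$ in $\mathcal E$ is $-(c_1^2c_4-2c_1c_2c_3+c_2^3)/c_1^4$. Cauchy's estimate gives the theorem with $C_0=\varepsilon_0^{-4}$.
\end{proof}

\subsection{Application to hypergeometric groups}
\begin{prop}\label{prop:arith}
Consider a sequence of pairs $(f,g)$ and of positive numbers $t\to0$ such that $t\log(g/f)\to\ell$ locally uniformly on the unit disc, with $\ell'(0)\neq0$. Suppose that on some circle $|x|=r<1$ the maximum, or the minimum, of $\Re\ell$ is attained only at $re^{\pm i\theta_0}$, where $\theta_0/\pi$ is irrational. Then all but finitely many of the groups $\Gamma(f,g)$ are arithmetic.
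\end{prop}

\begin{proof}
Exchanging $f$ and $g$ does not change the group, and changing $x$ to $-x$ replaces it by a conjugate of $\langle-A,-B\rangle$. So we may assume that the hypothesis concerns the maximum, and that $c=H_+'(0)\to+\infty$. Write $H_+=\sum h_jx^j$ and $H_-=\sum e_jx^j$. With the notation of Section~\ref{se:pingpong}, we will apply Theorem~\ref{thm:ineq} to $Y^lX^k\in\pm\Gamma(f,g)$. The sign does not affect the inequality.

\emph{Choice of $k$.} Let $\mathcal M=\max_j|h_j|r^j$, attained at $j=j_0$. By Cauchy's estimate on a larger circle, only $O(c)$ terms contribute to $H_+$ on $|x|=r$. So $\mathcal M\gtrsim c^{-1}\max_{|x|=r}|H_+|$, which is exponentially large in $c$. In particular $j_0\to\infty$.

Along a subsequence, $h_{j_0+j}r^{j_0+j}/\mathcal M\to b_j$ for every $j\in\Z$, where $|b_j|\le|b_0|=1$. Away from the angles $\pm\theta_0$, the function $|H_+|/\mathcal M$ is exponentially small. So the distribution with Fourier coefficients $b_j$ is supported on $\{\pm\theta_0\}$. As $(b_j)$ is bounded and real, $b_j=b\cos(j\theta_0+\theta_1)$ with $b\geq1$. Since $\theta_0/\pi$ is irrational, a diagonal argument gives indices $k$ with
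\[
|h_{k+1}|r^{k}\asymp\mathcal M,\qquad \tau:=h_k/h_{k+1}\to0,\qquad c\tau\to+\infty .
\]
In particular $|h_{k+i}|\lesssim|h_{k+1}|r^{-i}$ for all $i\ge0$.

\emph{Choice of $l$.} Put $s_0=0$ and $s_j=e_{j-1}/e_j$. The identity $H_-'=(\log H_-)'H_-$ reads
\[
\frac jc=s_j\Big(1+\sum_{i=2}^j\beta_i\,s_{j-1}\cdots s_{j-i+1}\Big),\qquad|\beta_i|\le O(1)^i .
\]
By induction on $j\le2c\tau$, the bracket is $1+o(1)$ and changes by $O(1/c)$ at each step. So $s_j-s_{j-1}\sim1/c$ and $s_j=o(1)$, uniformly in this range. Define
\[
\alpha_j=\frac1{e_jh_{k+1}}\sum_{i=0}^j(-1)^ih_{k+i}e_{j-i}=\sum_{i=0}^j(-1)^i\frac{h_{k+i}}{h_{k+1}}\,s_j\cdots s_{j-i+1}.
\]
Then $\alpha_0=\tau$ and $\alpha_j-\alpha_{j-1}\sim-1/c$. Let $l$ be the first index with $\alpha_l\le-2/c$. Then $l\sim c\tau$, so $l\to\infty$ and $l=o(c)$. Moreover $|\alpha_{l-j}|\lesssim (j+1)/c$, and along a subsequence $\alpha_{l-1}/\alpha_l\to\beta\in[1/2,2/3]$.

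\emph{The numbers $c_p$.} For $1\le p\le4$ write $X^k(Y^lX^k)^{p-1}v=f\cdot\sum_iy_{p,i}x^i$, and put $a_{p,j}=\sum_i(-1)^iy_{p,i}e_{j-i}$. The definitions of $X$ and $Y$ give $c_p=a_{p,l}$, $y_{1,i}=h_{k+i}$, and
\[
y_{p+1,i}=(-1)^ly_{p,k+l+i}+\sum_{j=1}^l(-1)^{j-1}a_{p,l-j}h_{k+i+j}.
\]
Put $y_1=h_{k+1}$ and $y_{p+1}=a_{p,l-1}h_{k+1}$. We claim that $|y_{p,i}|\lesssim|y_p|r^{-i}$, and that for $p\ge2$ we have $y_{p,0}\sim y_p$ and hence $a_{p,j}\sim y_pe_j$ for $j\le l$.

Indeed, assume this for $p$, and recall that $a_{1,j}=\alpha_je_jy_1$. In the recursion, the terms $j\ge2$ contribute $o(|y_{p+1}|r^{-i})$, because $s_j=o(1)$. Since $|a_{p,l-1}|\gtrsim|y_p|/c$, the first term is $O(cr^{-l}\mathcal M^{-1}|y_{p+1}|r^{-i})$, which is also negligible. The term $j=1$ gives the claim for $p+1$.

With $\rho=e_{l-1}h_{k+1}$ we conclude that $c_p\sim\beta c_1\rho^{p-1}$ for $p=2,3,4$. Also $|c_1/\rho|=|\alpha_l|/s_l\asymp1/l$. Therefore
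\[
\frac{|c_1^2c_4-2c_1c_2c_3+c_2^3|}{c_1^6}\sim\beta(1-\beta)^2\Big|\frac\rho{c_1}\Big|^3\asymp l^3\to\infty .
\]
The groups are Zariski dense, so by Theorem~\ref{thm:ineq} no subsequence consists of thin groups.
\end{proof}

\section{Almost all pairs}\label{se:random}

Let $\mathfrak B$ be the closure of the real span of the functions $\log\Phi_d$ under the norm
\[
\|\ell\|_*=\max_\pm\ \sup_{\lambda(x)>0}\frac{|\Re\ell(\pm x)-\ell(\pm|x|)|}{\lambda(x)} .
\]
Since $\Re\ell$ has mean zero on circles,
\begin{equation}\label{eq:growth}
|\Re\ell(x)|\le2\|\ell\|_*\log\frac2{1-|x|}.
\end{equation}
So convergence in $\mathfrak B$ implies locally uniform convergence. We have $1\le|1-x^e|/(1-|x|^e)\le e^{\lambda(x)}$ for every positive integer $e$, and $\Phi_d$ is a product of factors $(1-x^e)^{\pm1}$ with $e\mid d$. Also $\Phi_d(-x)=\Phi_{d'}(x)$ with $d/2\le d'\le2d$. Hence $\|\log\Phi_d\|_*\le d^{o(1)}$.

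\subsection{The limiting function}
\begin{lem}\label{lem:tail}
Let $\zeta_d$ be independent symmetric random variables with $\mathbb P(|\zeta_d|>y)\le2e^{-\varphi(d)y}$. If $D$ is larger than an absolute constant, then with probability at least $1-\exp(-D^{0.04})$ the sum $\ell_D=\sum_{D\le d<2D}\zeta_d\log\Phi_d$ satisfies $\|\ell_D\|_*\le D^{-0.04}$.
\end{lem}

\begin{proof}
We treat the sign $+$ in the norm; the other sign is the same with $d'$ in place of $d$. Outside an event of acceptable probability, all $|\zeta_d|\le D^{-0.95}$. We condition on these absolute values. Put $\epsilon=\exp(-D^{0.1})$ and $x=re^{i\theta}$.

On the circle $|x|=1-\epsilon$ we have $|\log\Phi_d|\le D^{0.1+o(1)}$. Apply Hoeffding's inequality at $D^{O(1)}/\epsilon$ equally spaced points. It shows that $|\ell_D|\lesssim D^{-1/4}$ on this circle, except with probability $\exp(-D^{0.2-o(1)})$. For $r\le1-2\epsilon$, Cauchy's estimates and evenness in $\theta$ then give
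\[
|\Re\ell_D(x)-\ell_D(r)|\lesssim D^{-1/4}\min\big(1,r\theta^2/(1-r)^2\big)\lesssim D^{-1/4}\lambda(x).
\]

Now let $r>1-2\epsilon$, and suppose first that $|1-x|\le D^{-2}$. Each $\log\Phi_d$ is holomorphic and bounded by $D^{o(1)}$ on the disc of radius $1/(8D)$ about $1$. So $|\Re\ell_D(x)-\ell_D(r)|\le D^{2.05+o(1)}\theta^2$, while $\lambda(x)\gtrsim\theta^2/|1-x|^2\ge D^4\theta^2$.

If instead $|1-x|>D^{-2}$, then $\lambda(x)\gtrsim D^{0.1}$. Roots of unity of order at most $4D$ are $\gtrsim D^{-2}$ apart. Hence for all $d$ but at most one, both $\log|\Phi_d(x)|$ and $\log\Phi_d(r)$ have modulus at most $D^{o(1)}$. These $d$ contribute at most $D^{0.05+o(1)}$ in total. The exceptional $d$ contributes at most $D^{-0.9}\lambda(x)$.
\end{proof}

In particular, the series \eqref{eq:ell} converges in $\mathfrak B$ almost surely.

\begin{prop}\label{prop:limit}
There are numbers $t=t_n\asymp n^{-1/2}$ such that, for a uniformly random pair in $\cP_n$, the function $t\log(g/f)$ converges in law in $\mathfrak B$ to the function $\ell$ of \eqref{eq:ell}.
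\end{prop}

\begin{proof}
Write $g/f=\prod\Phi_d^{m_d}$, where $m_d\in\Z$ and $m_1,m_2$ are even. Then $(\deg g,\deg f)=\sum_d\varphi(d)(m_d^+,m_d^-)\in(2\Z)^2$. Let the $m_d$ be independent, with probabilities proportional to $e^{-t\varphi(d)|m_d|}$. Choose $t$ so that both degrees have mean $n$. As $\#\{d:\varphi(d)\le y\}\asymp y$, we have $t\asymp n^{-1/2}$. Conditioning on both degrees being $n$ gives the uniform measure on $\cP_n$.

Let $D_0=(\log n)^{100}$ and $W=\sum_{d\geq D_0}\varphi(d)(m_d^+,m_d^-)$. We show that $W$ obeys the local central limit theorem on $(2\Z)^2$. Its covariance matrix has eigenvalues $\asymp t^{-3}$, and the third absolute moments of its summands add up to $O(t^{-4})$. So its characteristic function has the usual Gaussian limit and Gaussian bound at frequencies $|\vartheta|\le\varepsilon t$, for a small fixed $\varepsilon$. It suffices to show that the characteristic function is $o(t^3)$ on the rest of $[-\pi/2,\pi/2]^2$.

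By summing two geometric series, one sees that the factor of index $d$ has modulus bounded away from $1$ whenever $t\varphi(d)\le1$ and
\begin{equation}\label{eq:minor}
\operatorname{dist}\big(\varphi(d)\vartheta,2\pi\Z^2\big)\ge\varepsilon t\varphi(d).
\end{equation}
Let $y=t^{-1/4}$. Choose $(\log n)^2$ primes $p\in(D_0,2D_0]$. By the Siegel--Walfisz theorem, we can attach to them distinct primes $p'\in(2D_0,y]$ with $p'\equiv-1\pmod{p-1}$. Then $\gcd(p-1,p'-1)=2$. If $\varepsilon t\le|\vartheta|\le ty^2$, then \eqref{eq:minor} holds for $p$. If $|\vartheta|>ty^2$, B\'ezout's identity shows that it holds for $p$ or for $p'$. So the characteristic function is smaller than any power of $t$, as needed.

The indices $d<D_0$ contribute $O(D_0/t)=o(t^{-3/2})$ to the expected degrees. The local limit theorem therefore has two consequences. The conditioning event has probability $\asymp t^3$, and conditioning changes the law of $(m_d)_{d<D_0}$ by $o(1)$ in total variation.

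Apply Lemma~\ref{lem:tail} to $\zeta_d=tm_d$. For dyadic blocks with $D\ge D_0$ the exceptional probabilities add up to $o(t^3)$, so they remain negligible after conditioning. For smaller blocks we use the bound in total variation. Hence the tails of $\sum_d tm_d\log\Phi_d$ are uniformly small in probability. Finally, any fixed finite set of the variables $tm_d$ converges jointly in law to the variables $\xi_d/\varphi(d)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:limit} and Skorokhod's theorem, we may assume that $t\log(g/f)\to\ell$ in $\mathfrak B$ almost surely. Almost surely $\ell'(0)\ne0$. For $\varepsilon=\pm1$, let $\mathcal W_\varepsilon$ be the event that
\[
\ell(-\varepsilon|x|)\le\Re\ell(x)\le\ell(\varepsilon|x|)\qquad(|x|<1).
\]
The function $\Re\ell$ is not constant on any circle. So by continuity, $\mathcal W=\mathcal W_+\cup\mathcal W_-$ is the event that both extrema lie on the real axis for every radius. Put $\Pi=\mathbb P(\mathcal W)$.

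\emph{The event $\mathcal W$.} Changing $x$ to $-x$ if necessary, consider $\mathcal W_+$. Put $\ell_+=\ell$ and $\ell_-(x)=-\ell(-x)$. Call $\ell$ \emph{strict} if, for some $\kappa>0$ and both signs,
\[
\ell_\pm(|x|)-\Re\ell_\pm(x)\ge\kappa\lambda(x)\qquad(|x|<1).
\]
If $\ell\in\mathcal W_+$, then $\ell+y\log\frac{1+x}{1-x}$ is strict for every $y>0$. So each line in this direction contains at most one nonstrict point of $\mathcal W_+$. Since $(\xi_1,\xi_2)$ has a density, almost every $\ell\in\mathcal W_+$ is strict. For such an $\ell$ and all large $n$, hypothesis \eqref{eq:hyp} holds with $m=\kappa/(2t)$ and $K=4\|\ell\|_*/\kappa$. By Theorem~\ref{thm:thin}, the pair is positive and the group is thin and free on $A,B$. Freeness is unaffected by the signs of $A$ and $B$, because a nonabelian free group has trivial centre.

\emph{The complement of $\mathcal W$.} Here, for some rational $r$, one of the two extrema on $|x|=r$ is not attained on the real axis. For fixed $r$, the maximum of $\Re\ell$ on the circle is a convex function of $\xi_1$. At a point of differentiability, all maximizers have the same value of $\log|1-x|$. So almost surely they form a single conjugate pair. At a fixed nonreal point, the angular derivative of $\Re\ell$ is a nonconstant affine function of $\xi_1$, so it is almost surely nonzero. Hence a nonreal maximizer almost surely has argument outside $\pi\mathbb Q$. The same holds for the minimum.

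By Proposition~\ref{prop:arith}, the group is arithmetic for all large $n$. Also the pair is not positive for large $n$, since for a positive pair both extrema of $|g/f|$ on $|x|=r$ lie on the real axis. This proves assertions (1)--(3).

\emph{Bounds for $\Pi$.} The event $\mathcal W_+$ holds as soon as $-\xi_1$ and $\xi_2$ both exceed the norm of the sum of the terms $d\ge3$ in \eqref{eq:ell}. So $\Pi>0$.

By \eqref{eq:growth}, $\Re\ell(r\zeta)/\log(1-r)\to\xi_d/\varphi(d)$ as $r\to1$, when $\zeta$ is a primitive $d$-th root of unity. Thus $\mathcal W_+$ forces $\xi_1\le0\le\xi_2$, and $\xi_1\le\xi_d/2\le\xi_2$ for $d=3,4,6$. The variables $a=e^{-|\xi_1|}$ and $b=e^{-|\xi_2|}$ are uniform on $[0,1]$, and the two events $\mathcal W_\pm$ are equally likely. Therefore
\[
\Pi\le2\cdot\frac14\int_0^1\!\!\int_0^1\Big(1-\frac{a^2+b^2}2\Big)^3da\,db=\frac4{21}.
\]
This completes the proof. \qed

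\section{Remarks on open cases}\label{se:open}

Theorem~\ref{thm:main} leaves out a set of density zero, and the compactness arguments above give no rate of convergence. Positivity is not an exact criterion in every degree. The quintic pair $f=(x-1)^4$, $g=\Phi_5$ is not positive, yet its group is thin by \cite{BT}. The pairs with maximally unipotent monodromy have density zero, so the theorem does not determine the proportion of thin groups among them. Theorems~\ref{thm:thin} and~\ref{thm:ineq} remain available for special families.

We do not know whether every thin group arising from $\cP_n$ is virtually free. Our arithmeticity argument also depends on the presence of transvections. It does not apply to orthogonal hypergeometric groups, whose local monodromy at $1$ is a reflection, and it remains possible that almost all of those are thin.

\end{document}
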